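\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tl}{\tilde\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pol}{Pol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

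\title[Ap\'ery-like recursions and non-congruence modular curves]{Ap\'ery-like recursions and the reduction of modular curves for non-congruence subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zagier's sporadic sequences are exceptional integral solutions of the recursion
$$(n+1)^2u_{n+1}=(An^2+An+B)u_n-Cn^2u_{n-1}.$$
The first obstruction to integrality at a prime $p$ is the polynomial $(p!)^2u_p$.

The Markoff triples modulo $p$ define a modular curve for a subgroup of the modular group, in general non-congruence. It is a component of the moduli curve $Y_p$ of $\SL_2(\F_p)$-local systems on the line with four unipotent singularities.

In this paper we determine the reduction of $Y_p$ at the prime $p$ itself, for every $p>7$. In contrast with the classical modular curves of level $p$, the curve $Y_p$ has a smooth model which is finite over the open $\lambda$-line. Its special fiber is the Frobenius cover of the curve $(p!)^2u_p=0$, and its four components have irreducible reductions. We deduce an analogue of Kronecker's congruence and an explicit law for the decomposition of $p$ in the fibers of $Y_p$.
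\end{abstract}

\maketitle

\section{Introduction}

\noindent Ap\'ery's proof \cite{Ap} of the irrationality of $\zeta(2)$ uses the fact that the recursion
\begin{equation}\label{eq:rec}
(n+1)^2u_{n+1}=(An^2+An+B)u_n-Cn^2u_{n-1},\qquad u_{-1}=0,\quad u_0=1,
\end{equation}
has an integral solution for $(A,B,C)=(11,3,-1)$. Zagier \cite{Zag} found a short list of such triples with $C(A^2-4C)\neq0$ and conjectured that it is complete up to scaling. The resulting sporadic sequences are related modulo $p$ to Fourier coefficients of modular forms \cite{SB}. Kazalicki \cite{Kaz} proved the last of these congruences, for the triple $(17,6,72)$, by passing to a non-congruence subgroup.

There the subgroup is attached to a single sequence, and $p$ is a good prime for it. We prove a relation of another kind. It involves the whole family \eqref{eq:rec}, and $p$ is the level.

After scaling we may take $A=1+\lambda$ and $C=\lambda$, where $\lambda$ is a point of
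$$U=\Spec\Z[\lambda,1/(\lambda(1-\lambda))].$$
Then
$$\Lambda(\lambda,B)=(p!)^2u_p\in\Z[\lambda,B]$$
is monic of degree $p$ in $B$. It vanishes modulo $p$ whenever $\lambda$, $B$ and $u_p$ are $p$-integral, and it was studied for this reason by Dwork \cite{Dw} and Beukers \cite{Be}. Put
$$\cA=\F_p[\lambda,1/(\lambda(1-\lambda)),B]/(\Lambda),\qquad \cN=\Spec\cA .$$

Denote by $Y_p\to U_\Q$ the finite \'etale cover whose geometric fiber over $\lambda$ consists of the isomorphism classes of absolutely irreducible $\F_p$-local systems of rank two on $\PP^1\setminus\{0,1,\lambda,\infty\}$ with unipotent local monodromy. Its complex components are modular curves for subgroups of finite index in $\Gamma(2)$. One part of $Y_p$, which we call the \emph{Markoff curve}, has as its fiber the nonzero solutions in $\F_p$ of
\begin{equation}\label{eq:markoff}
x^2+y^2+z^2=xyz,
\end{equation}
taken up to changing two signs. Apart from these signs and the level two structure, it is Chen's curve of elliptic curves with an $\SL_2(\F_p)$-structure of trace $-2$ \cite{Ch1}. By Meiri and Puder \cite{MP}, its monodromy group is alternating or symmetric for a set of primes of density one, and then the subgroup is non-congruence.

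The general theory of Hurwitz spaces gives good reduction of $Y_p$ at the primes that do not divide $|\SL_2(\F_p)|$. It says nothing at $p$, which divides both the order of the group and every ramification index. For the classical curves $Y_0(p)$, $Y_1(p)$ and $Y(p)$, the special fiber at $p$ has several components crossing at the supersingular points \cite{KM}. Our main result shows that $Y_p$ behaves quite differently. Throughout we write $\ell=(p-1)/2$ and $\eps=(-1)^\ell$.

\begin{theorem}\label{thm:1}
Let $p>7$ be a prime, and let $\cY_p$ be the normalization of $U_{\Z_{(p)}}$ in $Y_p$.
\begin{itemize}
\item[(a)] The scheme $\cY_p$ is smooth over $\Z_{(p)}$, and $d\lambda/p$ generates its sheaf of relative differentials.
\item[(b)] As a scheme over $U_{\F_p}$, the special fiber of $\cY_p$ is $\Spec\cA^{1/p}$.
\item[(c)] Modulo $p$, the polynomial $\Lambda$ is a product of four factors that define smooth projective plane curves. One has degree $(p+3\eps)/4$ and three have degree $(p-\eps)/4$. Under (b) these curves correspond bijectively to the geometric components of $Y_p$, and the first corresponds to the Markoff curve.
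\end{itemize}
\end{theorem}

\begin{remark}\label{rem:1}
\begin{itemize}
\item[a)] Part (b) is an analogue of Kronecker's congruence for the modular equation. The curve $Y_p$ has a plane model $\Psi_p(\lambda,T)=0$, monic in $T$, with
$$\Psi_p(\lambda,T)\equiv\Lambda(\lambda,T^p)\pmod p .$$
This is proved at the end of Section \ref{sec:proof}.
\item[b)] The four plane curves are reductions of the classical Lam\'e spectral curves of order $\ell$. We do not use this, but we call them Lam\'e curves. By (a), every other component of positive genus in a semistable reduction of the compactification of $Y_p$ lies over $\lambda=0$, $1$ or $\infty$.
\item[c)] The same phenomenon is visible for $p=7$. There the Markoff curve is pulled back from the subgroup of index seven with cusp widths $3$ and $4$. For a suitable Hauptmodul $h$ of this subgroup, $j=h(h^2-112h+3024)^3/(432-7h)^3\equiv-h^7\pmod 7$.
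\end{itemize}
\end{remark}

Theorem \ref{thm:1} lets us read the decomposition of $p$ in the fields of definition of these non-abelian level structures off the recursion. We will see that $u_{p-1}$ is a unit of $\cA$. Put
\begin{equation}\label{eq:kappa}
\kappa(\lambda,B)=\frac{\lambda^p}{u_{p-1}}\sum_{n=1}^{p-1}\frac{1-\lambda^{p-n}}{n}\,u_{n-1}\in\cA .
\end{equation}

\begin{theorem}\label{thm:2}
Let $p>7$, let $\lambda_0\in\Z_p$ with $\lambda_0\not\equiv0,1\pmod p$, and put $q=(\lambda_0-\lambda_0^p)/p \bmod p$. The fiber of $Y_p$ over $\lambda_0$ is the spectrum of a product of $\Q_p$-algebras, one for each irreducible factor of $\Lambda(\lambda_0,B)$ in $\F_p[B]$. Suppose that a factor has degree $r$, multiplicity $e$ and a root $\beta$.
\begin{itemize}
\item[(a)] If $\kappa(\lambda_0,\beta)\neq q$, its algebra is a field with residue degree $r$, ramification index $pe$ and different $(p)$.
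\item[(b)] If $\kappa(\lambda_0,\beta)=q$, its algebra is the product of two fields of residue degree $r$, with ramification indices $1$ and $pe-1$.
\end{itemize}
In particular, the $\Q_p$-points over $\lambda_0$ correspond to the $\beta\in\F_p$ with $\Lambda(\lambda_0,\beta)=0$ and $\kappa(\lambda_0,\beta)=q$.
\end{theorem}

For example, the elliptic surface used in \cite{Kaz} gives a rational point of $Y_p$ over $\lambda_0=9/8$, so these two congruences must have a common solution. The triple $(17,6,72)$ scales to $(\lambda,B)=(9/8,3/4)$. For $p=11$ one finds that $\Lambda=0$ and $\kappa=q=-1$ at this point.

Earlier work on the Markoff curve has concentrated on its connectedness, which is essentially Baragar's conjecture \cite{Bar}. Bourgain, Gamburd and Sarnak \cite{BGS} found a giant component. Chen \cite{Ch1} showed that every component has degree divisible by $p$, which settled the conjecture for large $p$. Jabara \cite{Ja} has recently given a computer-assisted proof for all $p$. Theorem \ref{thm:1} uses none of these results. It shows that the curve stays irreducible even modulo $p$, and it explains Chen's factor $p$ as the degree of Frobenius.

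For the components of the moduli of $\SL_2(\F_p)$-structures other than the Markoff ones, Chen \cite{Ch2} proved that the map to the $j$-line has bad reduction above $p$. Bouw and Wewers \cite{BW1} computed the bad reduction of certain Hurwitz curves with ramification indices prime to $p$.

Our method comes from the work of Ihara \cite{Ih} and Mochizuki \cite{Mo}. The curve $\cN$ is Mochizuki's moduli space of nilpotent indigenous bundles on the four-pointed line. Its smoothness, the canonical lifting modulo $p^2$ (here given by $\kappa$), and the passage from such a bundle to a crystalline local system all belong to his theory. Bouw and Wewers \cite{BW2} related these bundles to polynomial solutions of differential equations and to Galois covers with bad reduction. In characteristic zero, the smoothness of the Lam\'e curves is due to Eremenko, Gabrielov, Mondello and Panov \cite{EGMP}. The new point is that Mochizuki's local systems fit into one family over a lifting of $\Spec\cA^{1/p}$, and that this family is all of $\cY_p$.

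In Section \ref{sec:markoff} we bound the degree of $Y_p$ by $p^2$. In Section \ref{sec:lame} we study $\cN$ through the polynomial solution of the differential equation attached to \eqref{eq:rec}. In Section \ref{sec:FF} we lift $\cA^{1/p}$ to a smooth ring $R$ of degree $p^2$ over the $\lambda$-line, and write down a Fontaine--Faltings module on $\PP^1_R$.

In Section \ref{sec:proof} we use purity of the branch locus to show that the resulting $p^2$ local systems are distinct, which gives Theorem \ref{thm:1}. Theorem \ref{thm:2} is deduced in Section \ref{sec:split}. From now on $p>7$.

\section{The curve $Y_p$ and Markoff triples}\label{sec:markoff}

In characteristic zero, the isomorphism classes of rank two $\F_p$-local systems on the geometric fibers of $\PP^1_U\setminus\{0,1,\lambda,\infty\}$ form a finite \'etale cover of $U_\Q$ \cite[Exp.~XIII]{SGA}. The curve $Y_p$ is an open and closed part of this cover. If $T$ is a scheme over $U_\Q$, a rank two local system on $\PP^1_T\setminus\{0,1,\lambda,\infty\}$ gives a map from $T$ to the cover. For connected $T$, it lands in $Y_p$ as soon as one geometric point does.

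A geometric point of $Y_p$ is given by unipotent matrices $M_1,\dots,M_4\in\SL_2(\F_p)$ with product $1$. For $\{i,j,k\}=\{1,2,3\}$ put $X_i=2-\tr(M_jM_k)$. We use three classical facts, for which see \cite{CL}. First, the character of the representation is determined by the traces of the $M_i$ and by $(X_1,X_2,X_3)$. Second, Fricke's relation holds, and in our coordinates it reads
\begin{equation}\label{eq:cubic}
(X_1+X_2+X_3)^2=X_1X_2X_3 .
\end{equation}
Third, the fundamental group of $U(\mathbb{C})$ acts by even words in the three Vieta involutions of \eqref{eq:cubic}.

An absolutely irreducible representation is determined by its character, and the origin corresponds to the character of the trivial representation. So the fiber of $Y_p$ injects into the set of nonzero solutions of \eqref{eq:cubic} in $\F_p$.

A nonzero solution has at most one zero coordinate. Its \emph{type} is the triple of signs $(\delta_1,\delta_2,\delta_3)$ with product $1$ such that $\delta_i=\left(\frac{X_i}{p}\right)$ whenever $X_i\ne0$.

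\begin{proposition}\label{prop:count}
Equation \eqref{eq:cubic} has $p^2$ nonzero solutions in $\F_p$. The Vieta involutions preserve the type. There are $p(p+3\eps)/4$ solutions of type $(1,1,1)$, and $p(p-\eps)/4$ of each of the other three types.
\end{proposition}

\begin{proof}
There are $p^2-3p+3$ lines through the origin on which $X_1X_2X_3(X_1+X_2+X_3)$ does not vanish identically, and each contains one nonzero solution. The three lines $X_i=X_1+X_2+X_3=0$ contain $p-1$ each. The remaining lines contain none. The total is $p^2$.

Consider the involution that changes $X_1$. If $X_2X_3\neq0$, then the type is determined by $X_2$ and $X_3$. If $X_2X_3=0$, then $X_1$ is a double root and the solution is fixed.

The map $(x,y,z)\mapsto(x^2,y^2,z^2)$ identifies the nonzero solutions of \eqref{eq:markoff}, up to changing two signs, with the solutions of type $(1,1,1)$. It is compatible with the Vieta involutions. The sign changes act freely, and \eqref{eq:markoff} has $p^2+3\eps p$ nonzero solutions \cite{Car}. The other three types are permuted by permuting the coordinates, so they have the same size.
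\end{proof}

In particular $Y_p$ has degree at most $p^2$ over $U_\Q$. We will see that equality holds. The Markoff curve is the part of type $(1,1,1)$.

\section{Polynomial solutions modulo $p$ and Lam\'e curves}\label{sec:lame}

In this section we work in characteristic $p$, and a prime denotes $d/dt$. Put
$$P=(t-e_1)(t-e_2)(t-e_3),\qquad Ly=(Py')'+ty,\qquad \rho_i=1/P'(e_i).$$
If $e_1=0$ and $P=t^3-At^2+Ct$, then
\begin{equation}\label{eq:L}
Lt^n=(n+1)^2t^{n+1}-An(n+1)t^n+Cn^2t^{n-1}.
\end{equation}
Hence $L$ preserves the space $\Pol$ of polynomials of degree less than $p$. Until Proposition \ref{prop:lame} we take $(e_1,e_2,e_3)=(0,1,\lambda)$. The usual recursion for tridiagonal determinants gives
$$\Lambda=\det(B-L\,|\,\Pol),$$
and over $\cA$ the polynomial $\sum_{n<p}u_n(t/\lambda)^n$ satisfies $Ly=By$.

\begin{proposition}\label{prop:H}
The element $u_{p-1}$ is a unit of $\cA$. Let $H\in\cA[t]$ be the monic multiple of $\sum_{n<p}u_n(t/\lambda)^n$. Then the discriminant of $PH$ is a unit. Moreover, there is $G\in\cA[t]$ of degree less than $p-1$, coprime to $H$, such that $f=G/H$ satisfies
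\begin{equation}\label{eq:f}
f'=\frac1{PH^2}-\sum_{i=1}^3\frac{\rho_i^p}{t-e_i}.
\end{equation}
The expansion $f=\sum_{n\geq1}f_nt^{-n}$ has
\begin{equation}\label{eq:fn}
f_n=\frac1n\sum_{i=1}^3\rho_i^pe_i^n\quad(1\le n<2p,\ n\neq p),\qquad f_p=-\rho_3^p\kappa .
\end{equation}
\end{proposition}

\begin{proof}
The first two claims can be checked at geometric points of $\cN$. By \eqref{eq:L}, a nonzero eigenvector of $L$ in $\Pol$ has degree $p-1$. Suppose that $H$ vanishes to order $m$ at a point, with $0<m<p$. The lowest term of $LH=BH$ gives $m^2=0$ if the point is a root of $P$, and $m(m-1)=0$ otherwise. So $PH$ has simple roots.

Over an \'etale cover of $\cN$ write $H=\prod(t-h_j)$. The residue of $1/(PH^2)$ at $h_j$ is the value of $-(PH')'/(P^2H'^3)$ there. It vanishes because $(PH')'=(B-t)H$. Thus
$$\frac1{PH^2}=\sum_i\frac{r_i}{t-e_i}+\sum_j\frac{\gamma_j}{(t-h_j)^2},$$
where the $\gamma_j=1/(PH'^2)(h_j)$ are units. The function $f=-\sum\gamma_j/(t-h_j)$ is defined over $\cA$ and has the form $G/H$ with $G$ as stated.

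At infinity $1/(PH^2)=t^{-2p-1}+\cdots$, and a derivative has no terms $t^{-kp-1}$. Hence $\sum r_ie_i^{kp}$ equals $0,0,1$ for $k=0,1,2$. The sums $\sum\rho_ie_i^k$ take the same values, so $r_i=\rho_i^p$. This proves \eqref{eq:f}, and the first formula in \eqref{eq:fn} follows by expanding it.

Since $\rho_2=-\lambda\rho_3$, that formula reads $f_n=\rho_3^p(\lambda^n-\lambda^p)/n$. The coefficient of $t^{n-1}$ in $H$ is $\lambda^{p-n}u_{n-1}/u_{p-1}$. The coefficient of $t^{-1}$ in $fH=G$ is zero, and this is the equation $f_p=-\rho_3^p\kappa$.
\end{proof}

\begin{proposition}\label{prop:smooth}
The curve $\cN$ is smooth, and $\nu=d\kappa+\lambda^{p-1}d\lambda$ generates $\Omega^1_{\cN}$.
\end{proposition}

\begin{proof}
Since $\cN$ has pure dimension one, it is enough to show that a tangent vector $\partial$ at a geometric point is zero if $\nu(\partial)=0$. Apply $\partial$ to the coefficients of $f$ and put
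$$\phi=\partial f-\frac{\rho_3^p\,\partial\lambda}{t-\lambda}.$$
As $\partial$ kills $p$-th powers, \eqref{eq:fn} gives $\phi=-\rho_3^p\nu(\partial)t^{-p}+O(t^{-2p})$. So $\phi$ vanishes to order at least $2p$ at infinity. Its denominator divides $(t-\lambda)H^2$, which has degree $2p-1$. Hence $\phi=0$.

Since $H(\lambda)\neq0$, we get $\partial\lambda=0$ and $\partial f=0$. Then $H$ divides $G\,\partial H$, so $\partial H=0$ because $\deg\partial H<p-1$. Finally, $LH=BH$ gives $\partial B=0$.
\end{proof}

To factor $\Lambda$ we use the symmetries of the four points, as in the classical division of Lam\'e polynomials into four species.

\begin{proposition}\label{prop:lame}
The curve $\cN$ is a disjoint union of four curves $\cN_0,\dots,\cN_3$, of degrees
$$d_0=(p+3\eps)/4,\qquad d_1=d_2=d_3=(p-\eps)/4$$
over $U_{\F_p}$. The closure of $\cN_a$ in $\PP^2$ is a smooth, geometrically irreducible curve of degree $d_a$. The map $\cN_a\to U_{\F_p}$ is generically \'etale, but not \'etale.
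\end{proposition}

\begin{proof}
Let $e_1,e_2,e_3$ be indeterminates. The involutions $\iota_i:t\mapsto e_i+P'(e_i)/(t-e_i)$, together with the identity, form a Klein four-group in $\PGL_2$. The group $\PGL_2$ acts on $\Pol$ by
$$y|g=(\det g)^{-\ell}(ct+d)^{2\ell}\,y(gt),\qquad g=\begin{pmatrix}a&b\\c&d\end{pmatrix}.$$
Translating $t$ and the $e_i$ by the same amount changes $L$ by a scalar, so to study $\iota_1$ we may assume $e_1=0$. Then
$$t^n|\iota_1=\eps\,C^{n-\ell}t^{2\ell-n}.$$
Since $2\ell-n\equiv-1-n\pmod p$, formula \eqref{eq:L} shows that $\iota_1$ commutes with $L$. The fixed space of $\iota_1$ has dimension $(p+\eps)/2$. By symmetry, the same holds for $\iota_2$ and $\iota_3$.

Thus $\Pol$ splits into four $L$-stable eigenspaces for the Klein group. Let $d_0$ be the dimension for the trivial character, and $d_1,d_2,d_3$ the others. Then $d_0+d_i=(p+\eps)/2$ for $i=1,2,3$, and $\sum d_a=p$. This gives the stated values.

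Let $\Lambda_a$ be the characteristic polynomial of $L$ on the $a$-th eigenspace, in the variable $B$. By Gauss's lemma it lies in $\F_p[e_1,e_2,e_3,B]$. The construction is compatible with affine changes of $t$. So $\Lambda_a$ is a form of degree $d_a$ in $e_2-e_1$, $e_3-e_1$ and $B-e_1$, monic in $B$. It defines a plane curve $\overline{\cN}_a$, which projects to the $\lambda$-line with degree $d_a$. The parts $\cN_a$ over $U$ are smooth and disjoint by Proposition \ref{prop:smooth}. The projection is separable because $d_a<p$.

We claim that the projection is unramified over $\lambda=0,1,\infty$. That is, $\Lambda_a$ has simple roots in $B$ when exactly two of the $e_i$ coincide. By symmetry we may take $e_1=0$, $C=0$ and $A\neq0$. The two eigenspaces of $\iota_1$ have bases
$$t^n\pm C^{n-\ell}t^{2\ell-n}\qquad(\ell<n\le2\ell),$$
with $t^\ell$ added for the plus sign. In these bases the entries of $L$ are polynomials in $A$ and $C$. At $C=0$ the matrices are triangular, with diagonal entries $-An(n+1)$. These entries are distinct for $\ell\le n\le2\ell$, since $n(n+1)\equiv(n-\ell)^2-\ell^2\pmod p$. The polynomial $\Lambda_a$ divides the characteristic polynomial of one of the two matrices, and the claim follows.

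Hence $\overline{\cN}_a$ is smooth. It is geometrically irreducible because any two plane curves meet. Finally, $d_a\geq2$ since $p>7$. As $\PP^1$ is simply connected, the projection ramifies somewhere, necessarily over $U$.
\end{proof}

\section{A family of Fontaine--Faltings modules}\label{sec:FF}

We first recall the case of Faltings's theory that we need \cite[\S II]{Fa}, in the formulation of \cite{LSZ}.

Let $\cZ$ be the $p$-adic completion of a smooth $\Z_p$-scheme, with a smooth relative divisor $D$. Write $F$ for the absolute Frobenius of the special fiber, and $\Omega$ for its sheaf of differentials with logarithmic poles along $D$. A \emph{Frobenius lift} $\Phi$ on an open set is required to satisfy $\Phi(z)=z^p(1+pa)$, with $a$ regular, whenever $z$ is a unit times an integer power of a local equation of $D$. It defines a linear map $\Phi/p:F^*\Omega\to\Omega$. Two lifts define a linear map $h_{\Phi',\Phi}$ from $F^*\Omega$ to functions. These maps are given by
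$$(\Phi/p)(F^*d\log z)=d\log z+da,\qquad h_{\Phi',\Phi}(F^*d\log z)=a'-a,$$
where $a'$ belongs to $\Phi'$.

Let $M$ be a vector bundle on the special fiber, with a subbundle $\Fil$ and an integrable connection $\nabla:M\to M\otimes\Omega$. Put $\gr M=\Fil\oplus M/\Fil$. Let $\theta:\Fil\to(M/\Fil)\otimes\Omega$ be induced by $\nabla$, and extend it by zero on $M/\Fil$. A structure of \emph{Fontaine--Faltings module} on $M$ (killed by $p$, with weights in $[0,1]$) consists of isomorphisms $\varphi_\Phi:F^*\gr M\to M$, one for each local Frobenius lift, such that for all sections $m$ of $\gr M$
\begin{align}
\nabla\varphi_\Phi(F^*m)&=(\varphi_\Phi\otimes\Phi/p)(F^*\theta m),\label{eq:FF1}\\
\varphi_{\Phi'}(F^*m)&=\varphi_\Phi(F^*m)+(\varphi_\Phi\otimes h_{\Phi',\Phi})(F^*\theta m).\label{eq:FF2}
\end{align}

The following is contained in Theorems 2.4, 2.6 and 2.6$'$ of \cite{Fa} and the explicit equations used to prove them. The logarithmic case is written out in \cite{LYZ}.

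\begin{theorem}[Faltings]\label{thm:faltings}
For every sufficiently small affine open $\Spf E\subset\cZ$ there is an exact contravariant functor $\DD$ from Fontaine--Faltings modules as above to $\F_p$-local systems on $\Spec E[1/p]\setminus D$. It preserves ranks and is compatible with restriction to smaller opens.

If $M$ has rank one and $\nabla$ has no poles, then $\DD(M)$ is unramified along $D$. If moreover $\Fil=0$ and $\varphi_\Phi(F^*m)=um$ for a basis $m$, then $\DD(M)$ is the Kummer character given by the $(p-1)$-st root of a lift of $u$.
\end{theorem}

We now choose the base. The ring $\cA^{1/p}$ is abstractly isomorphic to $\cA$, so it is smooth and lifts to a smooth $\Z_p$-algebra. Let $R$ be the $p$-adic completion of such a lift, and let $\sigma$ be a Frobenius lift on $R$. We regard $\cA$ as the subring of $p$-th powers in $R/p$. In particular, \emph{every element of $\cA$ has differential zero on $R/p$}.

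Choose $x,w\in R$ that lift $\lambda^{1/p}$ and $\kappa^{1/p}$, and put
\begin{equation}\label{eq:tl}
\tl=x^p+pw .
\end{equation}
Then $\tl$ lifts $\lambda$. Since $\sigma(x)^p\equiv x^{p^2}\equiv\tl^p\pmod{p^2}$, we have
\begin{equation}\label{eq:sigma}
\sigma(\tl)\equiv\tl^p+p\kappa\pmod{p^2}.
\end{equation}

Let $\cZ$ be the completion of $\PP^1_R$. Let $D$ consist of $\infty$ and the sections $(\tilde e_1,\tilde e_2,\tilde e_3)=(0,1,\tl)$. Since $d\lambda=0$, the form
$$\eta=\frac{dt}{P}=\sum_i\rho_i\,d\log(t-\tilde e_i)$$
is a global section of $\Omega$. It vanishes to order two along $\infty$.

For a local Frobenius lift $\Phi$, write $\Phi(t-\tilde e_i)=(t-\tilde e_i)^p(1+pa_i)$ and put $\alpha_\Phi=\sum\rho_i^pa_i \bmod p$. This is a regular function on the domain of $\Phi$, and
\begin{equation}\label{eq:alpha}
(\Phi/p)(F^*\eta)=\sum_i\rho_i^p\,d\log(t-e_i)+d\alpha_\Phi,\qquad h_{\Phi',\Phi}(F^*\eta)=\alpha_{\Phi'}-\alpha_\Phi .
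\end{equation}
The next proposition is the reason for the choice \eqref{eq:tl}.

\begin{proposition}\label{prop:alpha}
For every Frobenius lift $\Phi$ defined near $\infty$, the function $\alpha_\Phi-f$ vanishes to order at least $2p$ along $\infty$.
\end{proposition}

\begin{proof}
The section $F^*\eta$ vanishes to order $2p$ along $\infty$. By \eqref{eq:alpha} it is therefore enough to treat one lift. We take the one that equals $\sigma$ on $R$ and sends $t$ to $t^p$. For this lift
$$1-\sigma(\tilde e_i)t^{-p}=(1-\tilde e_i/t)^p(1+pa_i).$$
Taking logarithms gives
$$a_i\equiv\sum_{\substack{1\le n<2p\\ n\neq p}}\frac{e_i^n}{n}\,t^{-n}-\frac{\sigma(\tilde e_i)-\tilde e_i^{\,p}}{p}\,t^{-p}\pmod{p,\ t^{-2p}}.$$
The coefficient of $t^{-p}$ is zero for $i=1,2$, and it is $-\kappa$ for $i=3$ by \eqref{eq:sigma}. Multiply by $\rho_i^p$, sum over $i$, and compare with \eqref{eq:fn}.
\end{proof}

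Define a rank two bundle $M$ on $\PP^1_{R/p}$ as follows. On the affine line it has a basis $m_0,m_1$. Near $\infty$ it has the basis
\begin{equation}\label{eq:basis}
t^{-p}m_0,\qquad t^p(m_1+fm_0).
\end{equation}
Define an integrable connection by
$$\nabla m_0=0,\qquad\nabla m_1=m_0\otimes\sum_i\rho_i^p\,d\log(t-e_i).$$
The coefficients of $f$ lie in $\cA$, so $df=f'dt$, and \eqref{eq:f} gives
\begin{equation}\label{eq:nabla}
\nabla(m_1+fm_0)=m_0\otimes\frac{dt}{PH^2}.
\end{equation}
As $PH^2$ has degree $2p+1$, the connection has a logarithmic pole at $\infty$ in the basis \eqref{eq:basis}.

Let $\Fil$ be generated by
$$s=Hm_1+Gm_0=H(m_1+fm_0)$$
on the affine line, and by $ts$ near $\infty$. It is a subbundle, because $G$ and $H$ are coprime and $H$ is monic of degree $p-1$. On the affine line, $M/\Fil$ has a basis $v$ with $m_0\equiv Hv$ and $m_1\equiv-Gv$. Near $\infty$ it has the basis $t^{-1}v$. From \eqref{eq:nabla} we obtain
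\begin{equation}\label{eq:theta}
\theta s=v\otimes\eta .
\end{equation}

\begin{proposition}\label{prop:FF}
The formulas
$$\varphi_\Phi(F^*v)=m_0,\qquad\varphi_\Phi(F^*s)=m_1+\alpha_\Phi m_0$$
make $M$ a Fontaine--Faltings module. Let $\cZ^{\rm ord}$ be the complement of the zeros of $H$, an open set that contains $D$. On $\cZ^{\rm ord}$ the module $M$ is an extension of two modules of rank one without poles. The submodule is spanned by $m_0$, has $\Fil=0$, and satisfies $\varphi_\Phi(F^*m_0)=H^pm_0$.
\end{proposition}

\begin{proof}
On the affine line $\varphi_\Phi$ is clearly an isomorphism. Near $\infty$ it sends $F^*(t^{-1}v)$ to $t^{-p}m_0$, and it sends $F^*(ts)$ to
$$t^p(m_1+fm_0)+t^{2p}(\alpha_\Phi-f)\cdot t^{-p}m_0 .$$
By Proposition \ref{prop:alpha} these two sections form a basis. In view of \eqref{eq:theta}, conditions \eqref{eq:FF1} and \eqref{eq:FF2} for $m=s$ are the two identities \eqref{eq:alpha}. For $m=v$ they are trivial.

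Let $M_0$ be generated by $m_0$, or by $t^{-p}m_0$ near $\infty$. On $\cZ^{\rm ord}$ it is a complement to $\Fil$. Since $m_0\equiv Hv$, we have $\varphi_\Phi(F^*m_0)=H^pm_0$. So $M_0$ is a submodule with $\Fil=0$. Both $M_0$ and $M/M_0$ have horizontal local bases, so their connections have no poles.
\end{proof}

The local systems $\DD(M)$ come from a single local system $\V$ on $\PP^1_{R[1/p]}\setminus D$. To see this, take the $\GL_2(\F_p)$-torsor of bases of $\DD(M)$ over $\Spec E[1/p]\setminus D$, and normalize $E$ in it. The rings $E$ are excellent and the restriction maps between them are regular. So the normalizations are finite and commute with restriction. They glue to a finite cover of $\cZ$ with an action of $\GL_2(\F_p)$, which is algebraic by Grothendieck's existence theorem. The maps $\Spec E\to\PP^1_R$ are flat and jointly surjective, so this cover is a torsor over $\PP^1_{R[1/p]}\setminus D$.

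\section{Purity and the proof of Theorem \ref{thm:1}}\label{sec:proof}

Let $\cO$ be the $p$-adic completion of $\Z_p[\lambda,1/(\lambda(1-\lambda))]$. It is a regular domain of dimension two. We make $R$ an $\cO$-algebra by $\lambda\mapsto\tl$. The ring $\cA$ has degree $p$ over $\cO/p$, and $\cA^{1/p}$ has degree $p$ over $\cA$. Hence $R$ is finite and flat of degree $p^2$ over $\cO$. Write $R=R_0\times\dots\times R_3$, according to Proposition \ref{prop:lame}.

Let $K$ be the completion of the fraction field of $\cO$ at the prime $(p)$. Fix an algebraic closure $\overline K$, with residue field $k$. An $\cO$-homomorphism $\xi:R\to\overline K$ gives a local system $\V_\xi$ on $\PP^1_{\overline K}\setminus\{0,1,\lambda,\infty\}$. By reduction it also gives a root $B_\xi\in k$ of $\Lambda$ and a polynomial $H_\xi\in k[t]$.

\begin{proposition}\label{prop:V}
Each $\V_\xi$ is absolutely irreducible and has unipotent local monodromy. If $\V_\xi\cong\V_{\xi'}$, then $B_\xi=B_{\xi'}$.
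\end{proposition}

\begin{proof}
By Proposition \ref{prop:FF} and Theorem \ref{thm:faltings}, on small affine opens of $\cZ^{\rm ord}$ the local system $\V$ is an extension of two characters unramified along $D$. These opens cover $D$, so the local monodromy of $\V_\xi$ is unipotent. It follows that $\det\V_\xi$ is unramified on $\PP^1_{\overline K}$, hence trivial.

Complete $\overline K(t)$ for the Gauss valuation. The resulting field has residue field $k(t)$. The map $\xi$ extends to a homomorphism from $E$ to its valuation ring, for a small affine open $\Spf E\subset\cZ^{\rm ord}$ on which $m_0$ is a basis of $M_0$. So on the Galois group of this field, $\V_\xi$ has the constituents $\psi_\xi$ and $\psi_\xi^{-1}$, where $\psi_\xi$ is the unramified Kummer character given by the $(p-1)$-st root of $H_\xi^p$, or equivalently of $H_\xi$. This character is nontrivial, since $H_\xi$ is squarefree and nonconstant.

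If $\V_\xi$ were reducible over $\overline{\F}_p$, its constituents would be unramified on $\PP^1_{\overline K}$ and therefore trivial. This contradicts $\psi_\xi\neq1$.

If $\V_\xi\cong\V_{\xi'}$, then $H_\xi H_{\xi'}$ or $H_\xi/H_{\xi'}$ is a $(p-1)$-st power in $k(t)$. Both polynomials are monic and squarefree, and $p-1>2$, so $H_\xi=H_{\xi'}$. Then $LH=BH$ gives $B_\xi=B_{\xi'}$.
\end{proof}

Every connected component $\Spec R_a[1/p]$ contains such a point $\xi$. So $\V$ defines a map $\Spec R[1/p]\to Y_p$ over $U$. Let $S$ be the $p$-adic completion of the coordinate ring of $\cY_p$. By excellence, $S$ is normal and finite over $\cO$. The ring $S[1/p]$ is \'etale over $\cO[1/p]$, of degree at most $p^2$ by Section \ref{sec:markoff}. As $R$ is normal, our map gives a homomorphism of $\cO$-algebras $S\to R$.

\begin{proposition}\label{prop:iso}
The homomorphism $S\to R$ is an isomorphism.
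\end{proposition}

\begin{proof}
Let $k_a$ be the function field of $\cN_a$. Then $K_a=R_a\otimes_{\cO}K$ is a field with uniformizer $p$ and residue field $k_a^{1/p}$. The extension $k_a/\F_p(\lambda)$ is separable. So the maximal unramified subextension $K_a'$ of $K_a/K$ has residue field $k_a$, and $[K_a:K_a']=p$.

Let $I$ be the image of $S\otimes_{\cO}K$ in $\prod K_a$. Suppose that two $K$-homomorphisms $\xi,\xi':\prod K_a\to\overline K$ agree on $I$. Then $\V_\xi\cong\V_{\xi'}$, so $B_\xi=B_{\xi'}$ by Proposition \ref{prop:V}. This means that $\xi$ and $\xi'$ agree on $\prod K_a'$. By Galois theory, $I$ contains $\prod K_a'$. Hence $I=\prod I_a$, where each $I_a$ is either $K_a'$ or $K_a$.

Assume that $I_a=K_a'$. The kernel of $S\to R_a$ is a prime ideal lying over the zero ideal of $\cO$, so it is a minimal prime. Since $S$ is normal, the image $S_a$ of $S$ in $R_a$ is a direct factor of $S$. It is a normal domain, finite over $\cO$ and \'etale over $\cO[1/p]$. It is also \'etale above the prime $(p)$, because $S_a\otimes_{\cO}K=K_a'$.

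By the Zariski--Nagata purity theorem \cite[Exp.~X]{SGA}, $S_a$ is \'etale over $\cO$. Then $\Spec S_a/p$ is a finite \'etale cover of $U_{\F_p}$ with function field $k_a$, so it is $\cN_a$. This contradicts the last statement of Proposition \ref{prop:lame}.

Therefore $S\otimes_{\cO}K\to R\otimes_{\cO}K$ is surjective. The target has dimension $p^2$ and the source has dimension at most $p^2$, so the map is an isomorphism. Thus $S$ and $R$ have the same total ring of fractions. Both are the integral closure of $\cO$ in it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
By Proposition \ref{prop:iso}, the special fiber of $\cY_p$ is $\Spec R/p=\Spec\cA^{1/p}$. This is (b). The scheme $\cY_p$ is flat over $\Z_{(p)}$ with smooth fibers, so it is smooth. From \eqref{eq:tl} we get
$$d\tl=p\,(x^{p-1}dx+dw).$$
Under the isomorphism $\cA^{1/p}\to\cA$ given by the $p$-th power, the reduction of $x^{p-1}dx+dw$ corresponds to $\nu$. By Proposition \ref{prop:smooth} it vanishes nowhere. On the generic fiber $\lambda$ is \'etale. This proves (a).

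The factorization in (c) is Proposition \ref{prop:lame}. Each $R_a$ has geometrically irreducible smooth reduction, so it remains a domain after any finite extension of $\Z_p$. Hence $Y_p$ has at most four geometric components. We now know that $Y_p$ has degree $p^2$, so every nonzero solution of \eqref{eq:cubic} occurs in its fiber. By Proposition \ref{prop:count}, the four types give at least four components. So each type is one component and corresponds to one $R_a$. Comparing degrees, the Markoff curve corresponds to $R_0$.
\end{proof}

To prove Remark \ref{rem:1}a), choose a function on $\cY_p$ that reduces to $B^{1/p}$, and let $\Psi_p(\lambda,T)$ be its characteristic polynomial over $U_{\Z_{(p)}}$. Modulo $p$ it is the norm of $\Lambda(\lambda^{1/p},T)$ from $\F_p(\lambda^{1/p})$ to $\F_p(\lambda)$, which is $\Lambda(\lambda,T^p)$. Each $\Lambda_a$ is geometrically irreducible of degree between $2$ and $p-1$, so it is not a polynomial in $\lambda^p$ and $B$. Hence the $\Lambda_a(\lambda,T^p)$ are distinct irreducible polynomials over $\F_p(\lambda)$. It follows that $\Psi_p$ is squarefree, and $\Psi_p=0$ is birational to $Y_p$.

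\section{Decomposition of $p$ and the proof of Theorem \ref{thm:2}}\label{sec:split}

By Proposition \ref{prop:iso}, the fiber over $\lambda_0$ is the spectrum of $(R/(\tl-\lambda_0))[1/p]$. The local factors of $R/(\tl-\lambda_0)$ correspond to the closed points of $\cN$ over $\lambda_0\bmod p$, that is, to the irreducible factors of $\Lambda(\lambda_0,B)$ modulo $p$.

Fix a factor with degree $r$, multiplicity $e$ and root $\beta$. The completed local ring of $R$ at this point is $W[[z]]$, where $W$ is the ring of Witt vectors of $\F_{p^r}$. Write
$$\tl-\lambda_0=g(z)=g_0+g_1z+\cdots.$$
The local factor is $W[[z]]/(g)$. We have three pieces of information about $g$.

First, $\lambda-\lambda_0$ vanishes to order $e$ on $\cN$, so $g$ vanishes to order $pe$ modulo $p$. Second, $dg/dz$ is $p$ times a unit by Theorem \ref{thm:1}(a), so $g_1$ has valuation one. Third, $x(0)\equiv\lambda_0\pmod p$ gives $x(0)^p\equiv\lambda_0^p\pmod{p^2}$. Hence by \eqref{eq:tl}, $g_0$ is divisible by $p$ and
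$$g_0/p\equiv\kappa(\lambda_0,\beta)^{1/p}-q\pmod p .$$
As $q\in\F_p$, the coefficient $g_0$ has valuation one exactly when $\kappa(\lambda_0,\beta)\neq q$.

In that case the Weierstrass polynomial of $g$ is Eisenstein of degree $pe$. So $W[[z]]/(g)$ is the ring of integers of a totally ramified extension of $W[1/p]$ of degree $pe$. Its different is generated by $dg/dz$, hence by $p$. This proves (a).

Otherwise $p^2$ divides $g_0$, and the Newton polygon of $g$ has vertices at $(1,1)$ and $(pe,0)$. The Weierstrass polynomial is then the product of a linear factor and an Eisenstein polynomial of degree $pe-1$. This proves (b), and the statement about $\Q_p$-points follows. \qed

\section{Future work}

We have not described the reduction inside the residue discs of $\lambda=0,1,\infty$. By the proof of Proposition \ref{prop:lame}, the points of the Lam\'e curves over $\lambda=0$ are labelled by the integers $i=n-\ell$ with $0\le i\le\ell$. The case $p=7$ and the cusp widths suggest that for $i\geq1$ a single component
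$$w^i=z^{(p-1)/2}(1-z)^{(p+1)/2}$$
is attached at such a point. We have no proof of this. It would determine the growth of the powers of $p$ in the denominators of Fourier coefficients for these groups.

Our results do not settle Zagier's conjecture. They show that every integral triple with $p\nmid C(A^2-4C)$ gives a point on the special fiber of $\cY_p$. It would be interesting to know whether integrality at all primes forces these points to lift to points of $Y_p$ over one number field, as they do for the sporadic sequences.

\end{document}
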